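\documentclass[11pt]{article}
\title{On families of surfaces whose periods are Hodge generic\\ in Shimura varieties of mixed type $D_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{df}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{prop}{Proposition}[section]
\newenvironment{pf}{\par\noindent[Proof].\ }{\par\rightline{q.e.d.}\medskip}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\PP}{{\bf P}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

In 1979 P.~Deligne \cite{De} proposed to regard a Shimura variety as a moduli space of motives, and he classified the adjoint Shimura data that can be reached from abelian varieties. Three classes are left over: $E_6$, $E_7$ and the mixed type $D_n$. For $n\ge5$, a datum $(G,X)$ with $G$ adjoint and $\Q$-simple is of \emph{mixed type} $D_n$ if both $\so(2,2n-2)$ and $\so^*(2n)$ are factors of ${\rm Lie}\,G_\R$. Each of these factors alone leads to abelian varieties, the first by the Kuga--Satake construction and the second by quaternion multiplication. But they require different representations, and no abelian variety accounts for both.

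A point $x\in X$ puts a rational Hodge structure on ${\rm Lie}\,G$. We call $x$ \emph{motivic} if this structure is a direct summand of a tensor construction on the cohomology of a smooth projective variety, and \emph{Hodge generic} if its Mumford--Tate group is $G$. Whether the points of the three remaining classes are motivic is an open question (see \cite[\S8]{Mi}). The evidence has been indirect, such as the compatible $\ell$-adic systems of Klevdal and Patrikis \cite{KP} and the integral models of Bakker, Shankar and Tsimerman \cite{BST}. The constructions with exceptional groups in \cite{Yu} and \cite{BC} have other Hodge types (see \cite[Remark 1.2]{KP}). In mixed type, as far as we know, the only points known to be motivic are those on special subvarieties of abelian type.

The question treated here is whether a datum of mixed type occurs in geometry at all, that is, whether it can have a Hodge generic motivic point. We answer it affirmatively for infinitely many data. The simplest example is the surface
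\[
y^{14}=\bigl(4a(t)^3+27b(t)^2\bigr)\bigl(x^3+a(t)x+b(t)\bigr)^5,\qquad t=z+u^2,
\]
where $a,b$ are general polynomials of degrees $4,6$ and $z$ is a parameter. It gives the algebra $\so(2,22)\oplus\so^*(24)\oplus\so^*(24)$. We do not prove that all points of a mixed type datum are motivic: our families have smaller dimension than $X$. Nor do we treat $D_4$, $E_6$ or $E_7$.

The construction is a middle convolution in the sense of Katz \cite{Ka}, applied to a pull back of the arithmetic triangle group $(2,3,m)$, $m=7,9,11$, of Takeuchi's list \cite{Ta}. The Hodge theory of such operations is studied in \cite{DS} and \cite{DK}; we compute directly what we need. All varieties are over $\C$.

In Section 1 we construct surfaces $Y(z)$ and a Hodge substructure $H(z)$ of $H^2(Y(z),\Q)$. It is a vector space over a quaternion algebra.

In Section 2 we determine its Hodge numbers (Theorem 1).

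In Section 3 we give a basis of cycles and their intersection numbers, and we find the Zariski closure of the monodromy group (Theorem 2).

In Section 4 we obtain the main result, which reads as follows.

\subsection*{Theorem 3}
\emph{Let $m\in\{7,9,11\}$, and let $(F,n)$ be one of
\begin{itemize}
\item[\rm(I)] $F=\Q(\cos\frac{\pi}{m})$ and $5\le n\le17$,
\item[\rm(II)] $F=\Q(\cos\frac{\pi}{m},\cos\frac{2\pi}{N})$ with any $N\ge5$ prime to $2m$, and $n\in\{6,8,10,12\}$.
\end{itemize}
There is a Shimura datum $(G,X)$ of mixed type $D_n$, with $G$ the restriction of scalars of an absolutely simple $F$-group, which is the adjoint Mumford--Tate datum of $H(z)$ for very general $z$. The Hodge generic motivic points are dense in $X$.}

\medskip
In Section 5 we show that in case (I) with $n\ge9$ the monodromy group can be made arithmetic (Theorem 4). So the canonical local systems are of geometric origin on a curve which carries the fundamental group of the Shimura variety up to finite index.

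\section{A family of fibred surfaces with quaternion structure}

\subsection{The fibres}

Fix $m\in\{7,9,11\}$ and put $\zeta=e^{\pi i/m}$, $E=\Q(\zeta)$, $F_0=\Q(\zeta+\zeta^{-1})$. Set
\[
P=x^3+ax+b,\qquad \Delta=4a^3+27b^2,\qquad {\cal M}=\{(a,b)\in\C^2:\Delta\ne0\}.
\]
The smooth projective models of
\[
C(a,b):\quad y^{2m}=\Delta\,P^{m-2}
\]
form a family of curves over ${\cal M}$. Let $\mathbb W$ be the part of the local system $H^1(C(a,b),\Q)$ on which $y\mapsto\zeta y$ acts with eigenvalues of order $2m$. It is a variation of Hodge structure with an action of $E$, and
\[
\mathbb W\otimes\C=\bigoplus_{k\in(\Z/2m)^\times}\mathbb W_k ,
\]
where $\mathbb W_k$ belongs to the character of $dx/y^k$. Put $\eta=dx/y$ and let $\|\eta\|$ be its $L^2$ norm on $C(a,b)$.

\begin{lem}\label{fibre}
{\rm(1)} Each $\mathbb W_k$ has rank $2$. For $k=\pm1$ its Hodge numbers are $(1,1)$, and $\eta$ spans $\mathbb W_1^{1,0}$. For the other $k$ it has a single Hodge type, so it is unitary.

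{\rm(2)} Near a point of $\{\Delta=0\}$ other than the origin, the periods of $\eta$ are spanned by $\Delta^{\pm1/2m}f_\pm$ with holomorphic units $f_\pm$, and $\|\eta\|\asymp|\Delta|^{-1/2m}$. In particular the local monodromy of $\mathbb W_1$ has the eigenvalues $\zeta,\zeta^{-1}$.

{\rm(3)} The substitution $(a,b)\mapsto(c^2a,c^3b)$ multiplies the periods of $\eta$ by $c^{-1/2}$. The monodromy of $\mathbb W$ along $|c|=1$ is $-1$.
\end{lem}

\begin{pf}
(1) Let $\mu_k$ be the fractional part of $\frac12-\frac km$. The holomorphic forms in $\mathbb W_k$ are spanned by the $x^jP^{-\mu_k}dx$ with $0\le j<3\mu_k-1$. Their number is $\lfloor3\mu_k\rfloor$, and $\mu_{-k}=1-\mu_k$. So the rank is $2$. The number is $1$ exactly when $k/m$ is within $1/6$ of an integer. As $6<m<12$ and $k$ is odd, this means $k=\pm1$.

(2) Up to a constant $\eta=\Delta^{-1/2m}P^{-\mu}dx$ with $\mu=\frac12-\frac1m$. Let $x_1,x_2$ be the colliding roots of $P$, so that $\Delta$ is a unit times $(x_1-x_2)^2$. The integral of $P^{-\mu}dx$ from $x_1$ to $x_2$ is a unit times $(x_1-x_2)^{1-2\mu}$, hence a unit times $\Delta^{1/m}$. The integral from the third root to $\infty$ is a unit. In both cases the limit value is a beta integral. Since $4\mu<2<6\mu$, the integral of $|P|^{-2\mu}$ over $\C$ stays bounded above and below.

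(3) Use the isomorphism $(x,y)\mapsto(cx,c^{3/2}y)$.
\end{pf}

\subsection{Fibration over the $t$-line}

\begin{df}
A pair of polynomials $(a(t),b(t))$ is of \emph{type} $(d,e)$ if $\deg a=2d$, $\deg b=3d$, and $\Delta(t)$ has degree $s=6d-e$ and simple roots $t_1,\dots,t_s$.
\end{df}

The next lemma is classical (see \cite{St}, \cite{Za}).

\begin{lem}\label{pairs}
Pairs of type $(d,e)$ exist for $d=1,2,3$ and $0\le e\le5d-1$.
\end{lem}

\begin{pf}
Put $a=-3A$, $b=2B$, so that $\Delta=-108(A^3-B^2)$. For $e=0$ take $A=t^{2d}$, $B=2t^{3d}+1$. For $e=5d-1$ take
\[
\begin{array}{c|c|c}
A&B&A^3-B^2\\ \hline
t^2+2&t^3+3t&3t^2+8\\
t^4+4t&t^6+6t^3+6&-8t^3-36\\
t^6+4t^4+10t^2+6&t^9+6t^7+21t^5+35t^3+\frac{63}2t&27t^4+\frac{351}4t^2+216 .
\end{array}
\]
The covering $J=A^3/(A^3-B^2)$ has degree $6d$, and its monodromy over $\infty$ is a $(5d-1)$-cycle. For $1\le e<5d-1$ write this as the product of an $e$-cycle and a $(5d-e)$-cycle, and put the second cycle over a new branch point. The resulting covering is connected and still of genus $0$. Choose its coordinate so that $t=\infty$ is a pole of order $e$ and the finite poles are simple. The multiplicities over $0$ and $1$ are unchanged, so it is again of the form $A^3/(A^3-B^2)$.
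\end{pf}

Fix a pair of type $(d,e)$, and let $\mathbb V$ be the pull back of $\mathbb W$ to $\C-\{t_1,\dots,t_s\}$. Put
\[
\kappa=\frac d2-\frac e{2m}.
\]
Apply Lemma \ref{fibre}, using $c=t^d$ near infinity. We get
\begin{equation}\label{growth}
\|\eta\|\asymp|t-t_i|^{-1/2m}\quad(t\to t_i),\qquad \|\eta\|\asymp|t|^{-\kappa}\quad(t\to\infty),
\end{equation}
and the monodromy of $\mathbb V_1$ at infinity has the eigenvalues $e^{\pm2\pi i\kappa}$.

Let $W$ be a fibre of $\mathbb V$, and let $g_1,\dots,g_s\in SL_E(W)$ be the monodromies along a standard system of loops around $t_1,\dots,t_s$. Each $-g_i$ has order $m$, and the field $\Q[g_i]$ contains $F_0$.

\begin{lem}\label{quat}
The $g_i$ generate a quaternion division algebra $D_0$ over $F_0$, and $W$ is a free $D_0$-module of rank one. Any two of the $g_i$ which do not commute generate $D_0$ as a $\Q$-algebra.
\end{lem}

\begin{pf}
If all $g_i$ commuted, the monodromy group would be finite. The period map of $\mathbb V_1$ would then send a finite cover of the base to the unit disc, so it would be constant. This contradicts Lemma \ref{fibre}(2). A choice of $k\ne\pm1$ therefore realizes the monodromy group as a non-commutative subgroup of $SU(2)$ with traces in $E\cap\R=F_0$. Its $F_0$-span is a quaternion division algebra. Finally $\dim_\Q W=4[F_0:\Q]=\dim_\Q D_0$.
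\end{pf}

We identify $W$ with $D_0$. The monodromy acts from the left by elements of norm one. So $\mathbb V$ is a local system of right $D_0$-modules with the flat Hermitian form $\bar xx'$. The field $E$ commutes with the monodromy, so it acts through an embedding $E\subset D_0$.

\subsection{The surfaces $Y(z)$}

We take a Galois covering of the $t$-line by a $u$-line, branched over $\infty$ and over $r$ moving points $z_1,\dots,z_r$. There are two cases, and in both we put $n=rs$.

\medskip\noindent
{\bf Case (I).} Let $r=1$, $K=\Q$ and $u^2=t-z_1$. Take
\[
(d,e)=(2,12-n)\ \text{ if }9\le n\le12,\qquad (d,e)=(3,18-n)\ \text{ if }5\le n\le8\text{ or }13\le n\le17.
\]
Then $\frac12<\kappa<\frac32$.

\medskip\noindent
{\bf Case (II).} Let $r=2$, let $N\ge5$ be prime to $2m$, and let $K=\Q(\cos\frac{2\pi}N)$. We use the dihedral covering
\[
u^N+u^{-N}=\frac{2(2t-z_1-z_2)}{z_1-z_2}.
\]
Take $d=1$ and $0\le e\le3$. Then $n=12-2e$ and $\frac27\le\kappa\le\frac12$.

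\medskip
The Galois group acts on $K^r$ as a reflection group. Let $\mathbb U$ be the associated local system, with its invariant inner product. Put $F=F_0K$ and $D=D_0\otimes_\Q K$. The conductors of $E$ and $K$ are coprime, so $E\otimes K=EK$ is a field and $D$ is a quaternion algebra over $F$. It is ramified at a real place, so it is a division algebra. Then
\[
\mathbb L=\mathbb V\otimes_\Q\mathbb U\quad\text{on}\quad\Omega=\C-\{t_1,\dots,t_s,z_1,\dots,z_r\}
\]
is a local system of Hermitian $D$-spaces of rank $r$. Its monodromy at infinity has no eigenvalue $1$. This follows from $\kappa\notin\frac12+\Z$ in case (I), and from $(N,2m)=1$ in case (II). With the inclusion $\iota:\Omega\to\PP^1$ we set
\[
H(z)=H^1(\PP^1,\iota_*\mathbb L).
\]
As $z=(z_j)$ varies in the space $Z$ of $r$-tuples of distinct points different from the $t_i$, these spaces form a local system $\mathbb H$.

Let $Y(z)$ be a smooth projective model of the surface fibred over the $u$-line by the curves $C(a(t),b(t))$. The first cohomology of the $u$-line with coefficients in $H^1$ of the fibres is a direct summand of the Hodge structure $H^2(Y(z),\Q)$ (Zucker \cite[\S15]{Zu}). Since $\mathbb U$ is a summand of the direct image of $\Q$ from the $u$-line, $H(z)$ is in turn a summand of it. Over a dense open set $Z^\circ\subset Z$ the $Y(z)$ form a smooth projective family, and $\mathbb H$ is a direct summand of its variation of Hodge structure of weight two.

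\section{Hodge numbers of $H(z)$}

The field $EK$ acts on $H=H(z)$ by Hodge endomorphisms. Its complex embeddings are indexed by $\sigma=(k,l)$, where $l\in(\Z/N)^\times/\pm1$ is omitted in case (I). The real places of $F$ correspond to the pairs $(\pm k,l)$. We have
\[
H\otimes\C=\bigoplus_\sigma H_\sigma,\qquad H_{(k,l)}=H^1(\PP^1,\iota_*(\mathbb V_k\otimes\mathbb U_l)).
\]

\begin{thm}
We have $\dim_DH=n$, so $\dim H_\sigma=2n$. The Hodge numbers $(h^{2,0},h^{1,1},h^{0,2})$ of $H_\sigma$ are as follows.

{\rm(1)} For $k\ne\pm1$ they are $(n,n,0)$ or $(0,n,n)$.

{\rm(2)} For $k=\pm1$ they are $(1,2n-2,1)$ or $(0,2n,0)$. The first alternative holds in case {\rm(I)}, and for $l=1$ in case {\rm(II)}.
\end{thm}

\begin{pf}
The invariants of $\mathbb L$ have $D$-codimension $r$ at each $t_i$ and at $\infty$, and codimension $1$ at each $z_j$. There is no $H^0$ or $H^2$. So the Euler characteristic gives $\dim_DH=rs+r+r-2r=n$.

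(1) Here $\mathbb V_k\otimes\mathbb U_l$ is unitary and has a single Hodge type $(p,q)$. So $H_\sigma$ is the sum of a holomorphic part of type $(p+1,q)$ and an antiholomorphic part of type $(p,q+1)$. The local system is self-dual, hence isomorphic to its conjugate. So the two parts have equal dimension.

(2) Let $k=1$. The holomorphic $2$-forms on $Y(z)$ are the square integrable holomorphic $2$-forms on any dense Zariski open subset. Those belonging to $\mathbb V_1$ are therefore the forms $\eta\wedge f(u)du$ with
\[
\int\|\eta\|^2\,|f(u)du|^2<\infty .
\]
By \eqref{growth}, $f$ has no pole over the $t_i$, and no zero is imposed there.

In case (I) the forms in $H_\sigma$ are odd in $u$, so they are combinations of the $\eta\wedge u^\nu du/u$ with $\nu$ odd and positive. By \eqref{growth} the condition at infinity is $\nu<2\kappa$. Only $\nu=1$ satisfies it.

In case (II), $\mathbb U_l$ is induced from a character of the group of rotations. So we get the $\eta\wedge u^\nu du/u$ with $\nu\equiv l$ mod $N$. The condition at $u=0,\infty$ is $|\nu|<N\kappa$. As $\kappa\le\frac12$ there is at most one solution. As $N\kappa\ge\frac{10}7$ there is one for $l=1$.

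The determinant identifies $\mathbb V_1$ with its dual, and the polarization identifies that dual with $\mathbb V_{-1}$. Both identifications match the line of type $(1,0)$ with the annihilator of $\eta$. Hence
\[
h^{0,2}(H_{(1,l)})=h^{2,0}(H_{(-1,l)})=h^{2,0}(H_{(1,l)}),
\]
and the assertion follows.
\end{pf}

\section{Intersection form and monodromy group}

\subsection{A system $\{\delta_{ij}\}$ of cycles}

By Poincar\'e duality $H$ is the image of $H_1(\Omega,\mathbb L)$ in the locally finite homology. The intersection product gives it a nondegenerate skew-Hermitian form $h$ with values in $D$. We take $h$ linear in the second variable. It is invariant under the monodromy of $\mathbb H$.

We use the usual calculus of twisted cycles (\cite[\S2]{DM}, \cite{KY}). Take an arc between two punctures and a flat section along it. Suppose that at each end the section lies in the image of $g-1$, where $g$ is the local monodromy. Adding small circles at the ends then gives a compact cycle, and so an element of $H$. A common end of two arcs with sections $x,x'$ contributes $\pm\langle(1-g^{\pm1})^{-1}x,x'\rangle$ to their intersection number.

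Choose arcs $\gamma_{ij}\subset\C$ from $t_i$ to $z_j$ $(1\le i\le s,\ 1\le j\le r)$ with disjoint interiors. Trivialize $\mathbb V$ along the $\gamma_{i1}$ from its fibre at $z_1$, and define the $g_i$ by these arcs. Continue the trivialization to $\gamma_{i2}$ by turning around $t_i$. Along $\gamma_{ij}$ let $\alpha_j$ be a root, of square length $2$, of the reflection of $\mathbb U$ at $z_j$. In case (II), along $\gamma_{i1}\cup\gamma_{i2}$, the roots $\alpha_1,\alpha_2$ are independent and have inner product $\pm2\cos\frac\pi N$. Put
\[
\delta_{ij}=\gamma_{ij}\otimes(1\otimes\alpha_j)\in H .
\]
Let $T_{ij}$ be the monodromy of $\mathbb H$ when $z_j$ travels along $\gamma_{ij}$, turns once around $t_i$ and comes back.

\begin{prop}\label{cycles}
{\rm(1)} The $\delta_{ij}$ form a basis of $H$ over $D$.

{\rm(2)} For $i\ne i'$ we have
\[
h(\delta_{ij},\delta_{ij})=\pm\frac{1+g_i}{1-g_i},\qquad h(\delta_{i1},\delta_{i'1})=\pm1,\qquad h(\delta_{i1},\delta_{i2})\in2\cos\frac\pi N\cdot\Q[g_i]^\times .
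\]

{\rm(3)} $T_{ij}$ is the identity on $\delta_{ij}^\perp$. For the appropriate sense of turning, $T_{ij}\delta_{ij}=-\delta_{ij}g_i$.
\end{prop}

\begin{pf}
(1) It suffices to show independence. A relation gives a flat section on each component of the complement of the arcs, whose jumps across the arcs are the terms of the relation. On the unbounded component the section is zero, as there is no invariant at infinity. For $r=1$ this is the only component. For $r=2$, adjacent components are separated by some $\gamma_{i1}\cup\gamma_{i2}$. If the section is zero on one side, then on the other side it is a multiple both of $\alpha_1$ and of $\alpha_2$, so it is zero. Hence all jumps vanish.

(2) Apply the rule above. The operator $(1-g)^{-1}$ is $\frac12$ on $\alpha_j$ at $z_j$, and it is $(1-g_i)^{-1}$ at $t_i$. For the self-intersection the two ends give $\pm\bigl(2(1-g_i)^{-1}-1\bigr)$.

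(3) The motion is a full twist supported in a disc around $\gamma_{ij}$. The cycles in this disc map to $\delta_{ij}D$. So $T_{ij}-1$ has its image in $\delta_{ij}D$, and as $T_{ij}$ preserves $h$ it fixes $\delta_{ij}^\perp$. The arc returns to itself after turning once about each end. So its section is multiplied by the two local monodromies $g_i$ and $-1$.
\end{pf}

\begin{rem}\label{top}
This argument and the computation of $\dim_DH$ are topological. They use only the local monodromies at the $t_i$ and $z_j$, and the absence of invariants at infinity.
\end{rem}

\begin{prop}\label{alg}
The $T_{ij}$ generate $\End_D(H)$ as a $\Q$-algebra. Let $I\subset\{1,\dots,s\}$ be such that $H_I=\sum_{i\in I}\delta_{i1}D$ is nondegenerate and the $g_i$ $(i\in I)$ do not all commute. Then the $T_{i1}$ $(i\in I)$ generate $\End_D(H_I)$ as a $K$-algebra.
\end{prop}

\begin{pf}
Let ${\cal A}$ be the algebra generated, and write $p,q$ for double indices. As $T_p$ has order $m$, ${\cal A}$ contains the orthogonal projection $\pi_p$ onto $\delta_pD$. Put
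\[
{\cal A}_{pq}=\{x\in D:\ f(\delta_q)=\delta_px\ \text{ for some }f\in\pi_p{\cal A}\pi_q\}.
\]
Then ${\cal A}_{pq}{\cal A}_{qq'}\subset{\cal A}_{pq'}$. For $p=(i,j)$ we have $\Q[g_i]\subset{\cal A}_{pp}$. The element $\pi_p\pi_q$ gives $h(\delta_p,\delta_p)^{-1}h(\delta_p,\delta_q)\in{\cal A}_{pq}$, and hence $h(\delta_p,\delta_q)\in{\cal A}_{pq}$.

By Proposition \ref{cycles}(2) we get $1\in{\cal A}_{(i,1)(i',1)}$. So the diagonal algebra at $(1,1)$ contains every $g_i$, and therefore $D_0$. In case (II) the passage from $(1,1)$ to $(1,2)$ and back shows that it also contains $4\cos^2\frac\pi N$, which generates $K$. So it is $D$. Every index is linked to $(1,1)$ by nonzero intersection numbers, so ${\cal A}_{pq}=D$ for all $p,q$. Since $h$ is nondegenerate, this means ${\cal A}=\End_D(H)$. The proof of the second assertion is the same.
\end{pf}

\subsection{The Zariski closure}

Let $G_0=SU(H,h)$. It is a group over $F$, and at the place $v$ below $\sigma$ its complexification is $SO(H_\sigma)$. We write $H_v$ for this $2n$-dimensional representation. On it $T_{ij}$ has the eigenvalues $\lambda,\lambda^{-1},1,\dots,1$ with $\lambda$ of order $m$. Let $\Gamma\subset G_0(F)$ be the group generated by the $T_{ij}$. In case (I) it is the whole monodromy group.

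\begin{thm}
$\Gamma$ is Zariski dense in $\Res_{F/\Q}G_0$. Hence this group is the connected algebraic monodromy group of $\mathbb H$.
\end{thm}

\begin{pf}
Fix $v$, and let $\mathfrak m\subset\so(H_v)=\wedge^2H_v$ be the Lie algebra of the Zariski closure of $\Gamma$ in $SO(H_v)$. By Proposition \ref{alg} the group $\Gamma$ is irreducible on $H_v$. So $\mathfrak m$ acts semisimply.

(Step 1). \emph{We have $\wedge^2V\subset\mathfrak m$ for a nondegenerate subspace $V$ of dimension $4$.}

Take $I=\{i,i'\}$ with $g_ig_{i'}\ne g_{i'}g_i$. If $H_I$ were degenerate, the product of $\frac{1+g_i}{1-g_i}$ and $\frac{1+g_{i'}}{1-g_{i'}}$ would be $\pm1$, and $g_i,g_{i'}$ would commute. So $H_I$ gives a nondegenerate $V\subset H_v$ of dimension $4$. The group generated by $T_{i1},T_{i'1}$ is trivial on $V^\perp$, and it is irreducible on $V$ by Proposition \ref{alg}.

Write $V=\C^2\otimes\C^2$. In each factor $PGL_2$ the image has no fixed point on $\PP^1$, and it is generated by two elements of order $m\ge7$. So it is not contained in $A_4$, $S_4$, $A_5$ or the normalizer of a torus, and it is Zariski dense. The closure in the product cannot be the graph of an automorphism, because $V$ would then be reducible. So the closure is $SO(V)$.

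(Step 2). \emph{We have $\mathfrak m=\so(H_v)$.}

Enlarge $V$ to be maximal among the nondegenerate subspaces with $\wedge^2V\subset\mathfrak m$. Decomposing under $\so(V)$ we get
\[
\mathfrak m=\wedge^2V\oplus(V\wedge L)\oplus\mathfrak m',\qquad L\subset V^\perp,\quad\mathfrak m'\subset\wedge^2V^\perp,\quad\mathfrak m'L\subset L .
\]
Brackets in $V\wedge L$ give $\wedge^2(V\oplus L)\subset\mathfrak m$, and $V\oplus L$ is $\mathfrak m$-stable. Its radical has a stable complement. This complement contains $\so(V)(V\oplus L)=V$, and hence also $(V\wedge L)V=L$. So the radical is zero, and $L=0$ by maximality.

Thus $V$ is an irreducible $\mathfrak m$-submodule, and so is $T_{ij}V$. They meet, because $T_{ij}-1$ has rank $2$. Hence $V$ is $\Gamma$-stable, and $V=H_v$.

(Step 3). \emph{The places are independent.}

The algebras $\so(H_v)$ are simple. By Goursat's lemma it suffices to exclude that, for some $v\ne v'$, the Lie algebra of the closure in $SO(H_v)\times SO(H_{v'})$ is the graph of an isomorphism. As $n\ge5$, such an isomorphism is induced by an isometry $\phi:H_v\to H_{v'}$. The graph is normalized by $T_{ij}$, so $\phi T_{ij}\phi^{-1}=\pm T_{ij}$. The sign is $+$ because $m$ is odd. So $\phi$ commutes with $\Q[\Gamma]$. This algebra contains $F$ by Proposition \ref{alg}, which forces $v=v'$.
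\end{pf}

\section{Periods and Shimura data of mixed type}

\begin{thm}
In the cases {\rm(I)} and {\rm(II)}, and for very general $z$, the adjoint Mumford--Tate group of $H(z)$ is $G=\Res_{F/\Q}G_0^{\rm ad}$. With the conjugacy class $X$ of the Hodge homomorphism, it forms a Shimura datum of mixed type $D_n$. The Hodge generic motivic points are dense in $X$.
\end{thm}

\begin{pf}
Let $M$ be the generic Mumford--Tate group of $\mathbb H$ on $Z^\circ$. By the theorem of Deligne and Andr\'e \cite[Theorem 1]{An}, the connected algebraic monodromy group is a normal subgroup of $M^{\rm der}$. By Theorem 2 it is $\Res_{F/\Q}G_0$. The group $M$ commutes with $EK$, so it preserves each $H_\sigma$. By Schur's lemma the centralizer of $\Res_{F/\Q}G_0$ in $M$ acts by scalars on each $H_\sigma$. Hence $M^{\rm der}=\Res_{F/\Q}G_0$ and $M^{\rm ad}=G$.

Theorem 1 determines the component at $v$ of the Hodge cocharacter. The polarization shows that the Weil operator gives a Cartan involution, and this determines the real form:
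\[
\begin{array}{c|c|c}
\text{Hodge numbers}&\text{coweight of }\so(2n,\C)&\text{real form}\\ \hline
(1,2n-2,1)&(1,0,\dots,0)&\so(2,2n-2)\\
(n,n,0),\ (0,n,n)&(\frac12,\dots,\frac12,\pm\frac12)&\so^*(2n)\\
(0,2n,0)&0&\so(2n).
\end{array}
\]
In each row the weights on the Lie algebra lie in $\{-1,0,1\}$. The first row occurs by Theorem 1(2). The second occurs because $(\Z/2m)^\times\ne\{\pm1\}$. Since $G$ is $\Q$-simple, $(G,X)$ is a Shimura datum of mixed type $D_n$.

Let $x\in X$ be the period of a very general $z$. It is Hodge generic. It is motivic because ${\rm Lie}\,G$ is a Hodge substructure of $\End H^2(Y(z),\Q)$. For $g\in G(\Q)$ the point $gx$ defines an isomorphic Hodge structure. These points are dense in $X$ by real approximation.
\end{pf}

\begin{rem}
By Deligne's classification \cite[\S2.3]{De}, a very general $H(z)$ is not in the tensor category generated by the Hodge structures of abelian varieties. In case {\rm(II)} the degree of $F$ is unbounded, so we obtain infinitely many different data.
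\end{rem}

\section{Arithmeticity of the monodromy group}

In this section we are in case (I) with $9\le n\le17$, and we write $\gamma_i,\delta_i,T_i$ for $\gamma_{i1},\delta_{i1},T_{i1}$. We follow the strategy of Venkataramana \cite{V2}: a degenerate subspace gives unipotent elements, and then we raise the rank step by step.

\subsection{Choice of the fibration}

\begin{lem}\label{disc}
The pair $(a,b)$ can be chosen so that some disc $\Theta$ contains exactly six of the $t_i$, and $\mathbb V$ has monodromy $-1$ along $\partial\Theta$.
\end{lem}

\begin{pf}
In our range $e<2d$. By Lemma \ref{pairs} there is a pair $(a_1,b_1)$ of type $(d-1,e)$. Let $\Delta_1$ be its discriminant, and translate $t$ so that $b_1(0)\Delta_1(0)\ne0$. For small $\varepsilon\ne0$ put
\[
a=t^2a_1+\varepsilon^2,\qquad b=t^3b_1 .
\]
The difference $\Delta-t^6\Delta_1$ has degree $4d<6d-e$. So $\Delta$ has degree $6d-e$, and it has a simple root near each root of $\Delta_1$. As $\varepsilon\to0$,
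\[
\varepsilon^{-6}\Delta(\varepsilon\tau)\longrightarrow4\bigl(a_1(0)\tau^2+1\bigr)^3+27b_1(0)^2\tau^6 ,
\]
and the limit has six distinct roots. So $(a,b)$ is of type $(d,e)$. Take for $\Theta$ a fixed small disc about $0$. Its boundary is homotopic in ${\cal M}$ to the loop of Lemma \ref{fibre}(3).
\end{pf}

We place $z_1$ and $\gamma_1,\dots,\gamma_6$ inside $\Theta$. Then $\mathbb L$ has trivial monodromy along $\partial\Theta$.

\subsection{Unipotent elements}

Let $v_1$ be the place $k=\pm1$ of $F$. There $D$ splits, and $(H,h)$ corresponds to a real quadratic space $Q$. We normalize it to have signature $(2,2n-2)$. A $D$-subspace $H'$ of rank $j$ gives a subspace $Q(H')$ of dimension $2j$. In particular $H$ has no totally isotropic subspace of rank $2$.

For a nondegenerate $H'\subset H$ we let $SU(H')$ act trivially on $H'^\perp$. Call $H'$ \emph{full} if $\Gamma$ contains an arithmetic subgroup of $SU(H')$. For an isotropic vector $\epsilon\in H'$ let $R(H',\epsilon)$ be the unipotent radical of the stabilizer of $\epsilon D$ in $SU(H')$. If $H'$ has rank at least $3$, this is a Heisenberg group whose centre is $F$ and whose abelianization is
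\begin{equation}\label{ab}
{\rm Hom}_D\bigl((H'\cap\epsilon^\perp)/\epsilon D,\ \epsilon D\bigr).
\end{equation}

\begin{lem}\label{crit}
Let $H'$ be nondegenerate of rank at least $7$. Suppose that the image of $\Gamma\cap R(H',\epsilon)$ spans \eqref{ab} over $\Q$, and that an element of $\Gamma\cap SU(H')$ moves $\epsilon D$. Then $H'$ is full.
\end{lem}

\begin{pf}
We use the theorem of Raghunathan and Venkataramana (\cite{V1}; see also \cite[\S1.2]{BM}): in an almost $\Q$-simple group of real rank at least $2$, a subgroup of an arithmetic group has finite index if it contains lattices in the unipotent radicals of two opposite proper minimal parabolic $\Q$-subgroups.

The group $\Res_{F/\Q}SU(H')$ has $\Q$-rank one and real rank at least $2$, and $\Gamma$ preserves a lattice in $H$. By the first hypothesis $\Gamma\cap R(H',\epsilon)$ is Zariski dense in $\Res_{F/\Q}R(H',\epsilon)$, so it is a lattice there. By the second, the same holds for another isotropic line. The two lines are not orthogonal, so their stabilizers are opposite.
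\end{pf}

\begin{thm}
For the pair of Lemma \ref{disc} the monodromy group $\Gamma$ is arithmetic. Consequently there are a connected Shimura variety ${\cal S}$ of the datum $(G,X)$ and a morphism from a smooth algebraic curve $Z_1$ to ${\cal S}$ with the following properties.

{\rm(1)} The image of $\pi_1(Z_1)$ has finite index in $\pi_1({\cal S})$.

{\rm(2)} The local system on ${\cal S}$ attached to any representation of $G$ pulls back to a local system of geometric origin on $Z_1$.
\end{thm}

\begin{pf}
Let $H_j$ be the span of $\delta_1,\dots,\delta_j$.

(Claim 1)\quad \emph{$H_5$ is nondegenerate, and $T_1,\dots,T_5$ generate the $\Q$-algebra $\End_D(H_5)$.}

Take an open disc in $\Theta$ which contains $\gamma_1,\dots,\gamma_5$ but not $t_6$. The monodromy of $\mathbb L$ along its boundary is inverse to that at $t_6$, so it has no invariants. By Remark \ref{top} we may use this disc in place of $\C$. Hence $H_5$ is nondegenerate.

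The product of $g_1,\dots,g_6$ in a suitable order is $-1$. If $g_1,\dots,g_5$ commuted, all six would commute, and each would be $g_1^{\pm1}$. The product would be an even power of $g_1$, which has odd order. So they do not commute, and Proposition \ref{alg} applies.

(Claim 2)\quad \emph{There is a full isotropic subspace of rank $7$.}

Take a nonzero flat section $\varphi$ of $\mathbb L$ on the annulus $\Theta-(\gamma_1\cup\dots\cup\gamma_6)$, and put $\epsilon=\partial\Theta\otimes\varphi$. Then $\epsilon=\sum_{i\le6}\delta_ix_i$, where $x_i\ne0$ is the jump of $\varphi$ across $\gamma_i$. As $\partial\Theta$ misses these arcs, $\epsilon$ is orthogonal to $H_6$. So $H_6=H_5\oplus\epsilon D$ has the radical $\epsilon D$. Choose $j$ with $h(\epsilon,\delta_j)\ne0$. Then $H'=H_6+\delta_jD$ is nondegenerate, $H'\cap\epsilon^\perp=H_6$, and $T_j$ moves $\epsilon D$.

Let $\gamma'\subset\Theta$ be a second arc from $t_1$ to $z_1$ such that $\gamma_1\cup\gamma'$ is a Jordan curve surrounding $t_2,\dots,t_6$. Let $T'\in\Gamma$ be its monodromy. For a flat section $\psi$ on the annulus between this curve and $\partial\Theta$ we have
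\[
\gamma'\otimes\psi-\gamma_1\otimes\psi=\pm\,\partial\Theta\otimes\psi .
\]
Choose $\psi$ with $\gamma_1\otimes\psi=\delta_1$. Then $\delta'=\gamma'\otimes\psi$ equals $\delta_1+\epsilon y$ with $y\ne0$. By Proposition \ref{cycles}(3), $T'$ fixes $\delta'^\perp$ and $T'\delta'=-\delta'g_1$. So $T_1$ and $T'$ both fix $H_6^\perp$, and they induce the same map on $H_6/\epsilon D$. But
\[
T'\delta_1=T_1\delta_1-\epsilon y(g_1+1)\ne T_1\delta_1 .
\]
Hence $T_1^{-1}T'$ lies in $R(H',\epsilon)$ and has a nonzero image in ${\rm Hom}_D(H_5,\epsilon D)$. This is a simple $\End_D(H_5)$-module. By Claim 1 the conjugates of $T_1^{-1}T'$ under $\langle T_1,\dots,T_5\rangle$ span it over $\Q$. By Lemma \ref{crit}, $H'$ is full.

(Claim 3)\quad \emph{The closure of $\Gamma$ in the Lie group $SO(Q)$ contains the identity component.}

By Claim 2, $\Gamma$ contains a subgroup of rank $[F:\Q]\ge3$ in the centre of $R(H',\epsilon)$. This subgroup is not discrete at $v_1$. So the closure has a nonzero Lie algebra. By Theorem 2 that is an ideal of the simple algebra $\so(Q)$.

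(Claim 4)\quad \emph{A full isotropic subspace $H'\ne H$ of rank $j\ge7$ lies in a full subspace of rank $j+1$.}

The space $Q(H')$ has signature $(2,2j-2)$, and its orthogonal complement is negative definite. The plane $Q(\delta_1D)$ is nondegenerate and orthogonal to the totally isotropic plane $Q(\epsilon D)$, so it is negative definite. By Claim 3 we can find $g\in\Gamma$ such that $Q(g\delta_1D)$ is close to a negative plane in $Q(H')$ but is not contained in $Q(H')$. Write
\[
g\delta_1=\beta+\beta',\qquad\beta\in H',\quad0\ne\beta'\in H'^\perp .
\]
Then $Q(\beta D)$ is negative definite, and $H''=H'\oplus\beta'D$ is nondegenerate.

Put $H^0=H'\cap\beta^\perp$. It has rank at least $6$, and $Q(H^0)$ has signature $(2,2j-4)$. So $H^0$ is isotropic at $v_1$. At the finite places, and at the other real places (where $D$ is ramified), every skew-Hermitian space of this rank is isotropic. For quaternionic skew-Hermitian spaces of rank at least $3$ over a number field, isotropy at all places implies isotropy (\cite[Chapter 10, \S4]{Sc}). So there is an isotropic vector $\epsilon'\in H^0$.

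The element $T=gT_1g^{-1}$ fixes $H^0$ pointwise, and $H'+TH'=H''$. Both $H'$ and $TH'$ are full and contain $\epsilon'$. As $H^0\not\subset\epsilon'^\perp$, we have
\[
(H'\cap\epsilon'^\perp)+(TH'\cap\epsilon'^\perp)=H''\cap\epsilon'^\perp .
\]
So the elements of $\Gamma$ in $R(H',\epsilon')$ and in $R(TH',\epsilon')$ together span the abelianization of $R(H'',\epsilon')$. Moreover $\Gamma\cap SU(H')$ moves $\epsilon'D$. By Lemma \ref{crit}, $H''$ is full.

\medskip
By Claims 2 and 4 the space $H$ is full, that is, $\Gamma$ is arithmetic. Take a connected Shimura variety ${\cal S}=\Gamma_1\backslash X^+$ of neat level, where $X^+$ is the component containing the periods. Let $Z_1\to Z^\circ$ be the finite \'etale covering defined by the inverse image of $\Gamma_1$ in $\pi_1(Z^\circ)$. The period map $Z_1\to{\cal S}$ is algebraic by Borel's theorem. It satisfies (1) because $\Gamma$ is arithmetic. Every representation of $G$ is a summand of a tensor construction on $H$. So its local system on $Z_1$ is a summand of the cohomology of fibre powers of the family $Y(z)$, and this is (2).
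\end{pf}

\end{document}
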